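# Lower bound theorem for polyhedral normal pseudomanifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We extend the lower bounds for the edges and facets of a normal pseudomanifold from simplicial complexes to arbitrary cell structures with the intersection property. In particular, the toric $g_2$ of every polyhedral manifold and of every Gorenstein\* lattice is non-negative. The bound for facets becomes a self-dual inequality for vertex-facet incidences. As an application, we answer a question of Ziegler and thereby complete the description of the cone of $f$-vectors of cellular 3-spheres. The proofs are elementary.

## 1. Introduction

According to the lower bound theorem (LBT), a $d$-dimensional simplicial normal pseudomanifold has at least as many faces of each dimension as a stacked sphere with the same number of vertices. In this paper the faces are no longer required to be simplices. We prove that every *polyhedral* normal pseudomanifold $X$ of dimension $d\ge2$ satisfies

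$$g_2(X):=f_1+\sum_{P}(|P|-3)-(d+1)f_0+\binom{d+2}{2}\ \ge\ 0,\tag{1}$$

$$f_{0d}\ \ge\ d\,(f_0+f_d)-(d+2)(d-1).\tag{2}$$

Here $P$ runs over the 2-faces, $|P|$ is the number of vertices of $P$, and $f_{0d}$ is the number of incident vertex-facet pairs. For simplicial $X$, these are the bounds of the LBT for edges and for facets. (See Theorems 1, 2 and 3 below.)

The simplicial LBT is the work of Walkup, Barnette, Klee, Kalai, Fogelsanger and Tay, and Bagchi and Datta [1] gave a combinatorial proof. It has since been strengthened within the simplicial category. Murai and Novik [11] proved $g_2\ge\binom{d+2}{2}m$ for $d\ge3$, where $m$ is the least number of generators of the fundamental group. Cruickshank, Jackson and Tanigawa [7] extended the case of equality to circuits of the simplicial matroid.

Much less was known for other cells. Kalai [9] deduced (1) for convex polytopes from a rigidity theorem of Whiteley [15], and raised the corresponding problem for polyhedral manifolds. For $d\ge 3$, the number $g_2$ is an entry of the toric $g$-vector, which Stanley [13, Conjecture 4.2] conjectured to be non-negative for all Gorenstein\* lattices. Billera and Nevo [5] verified this for a family of non-polytopal spheres, and Xue [17] obtained lower bounds for cellular pseudomanifolds with few vertices.

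For 3-spheres, (1) and (2) are the same inequality. Ziegler [18] recorded it as open, and showed that it was the one missing step in describing the cone of their $f$-vectors (see also [6]). For $d\ge4$ we have not found (2) in the literature even for general convex polytopes. Nevo, Pineda-Villavicencio, Ugon and Yost [12] proved it for polytopes with a single non-simplex facet.

Whiteley's theorem needs a realisation in which all faces are flat, and a cellular sphere may have none. Our proof flattens only one facet at a time, while the parts of the complex not yet treated are shrunk to points. Peeling a connected set of vertices and keeping track of the resulting components is an idea from the proofs of Barnette [2, 3] and Klee [10]. The shrinking step generalises Whiteley's vertex splitting [16]. The main new ingredients are Lemmas 5.2 and 6.2, which allow a whole piece of a facet to be peeled off at once.

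We also obtain the bounds for the intermediate dimensions in several cases, including all cell complexes of dimension at most four. We do not obtain them in full generality. Nor do we classify the cases of equality or extend the term of Murai and Novik.

Section 2 contains definitions and two connectivity properties. Section 3 describes the induction, and Section 4 its linear algebra. We prove (1) in Section 5 and (2) in Section 6. Section 7 assembles the LBT and applies it to 3-spheres. Section 8 lists what remains open.

## 2. Preliminaries

**Definition 2.1.** For $d\ge0$, let $\mathcal N(d)$ be the class of finite graded lattices of length $d+2$ such that

- every interval of length 2 has exactly four elements, and
- every interval of length at least 3 remains connected when its two ends are removed.

Its members are called *polyhedral normal pseudomanifolds* of dimension $d$.

A regular cell complex is *strongly regular* if any two cells meet in a cell, possibly empty. The class $\mathcal N(d)$ contains the face lattices of simplicial normal pseudomanifolds and of strongly regular decompositions of closed connected manifolds. It also contains all Gorenstein\* lattices of length $d+2$.

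Let $X\in\mathcal N(d)$. The *faces* of $X$ are its elements other than $\hat1$. The dimension of an element is its rank minus one, and the $d$-faces are the *facets*. The class is closed under passing to intervals and to the dual $X^*$. We write $\partial\alpha=[\hat0,\alpha]$ and $\operatorname{lk}(\alpha)=[\alpha,\hat1]$. The vertex set is $V$, the edge graph is $G(X)$, and the facet graph is $\Lambda(X)=G(X^*)$.

The following facts will be used freely.

- An element of positive dimension covers at least two elements, so it is their join. Hence every element is the join of its vertices, and we identify it with its vertex set. Intersections of faces are faces, and an element of dimension $k$ has at least $k+1$ vertices.
- Applied to $\operatorname{lk}(\alpha)$, this shows that if $\alpha$ is properly contained in a facet $F$, then some face covering $\alpha$ is not contained in $F$.
- By induction on $d$, the graph $G(X)$ is connected for $d\ge1$. So the members of $\mathcal N(1)$ are polygons, and every 2-face is an induced cycle of $G(X)$.
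- Two non-adjacent vertices lie in at most one 2-face. A 2-face not contained in a face $F$ meets $F$ in at most an edge.

For a vertex $x$, we identify the vertices of $\operatorname{lk}(x)$ with the neighbours of $x$. The edges of $\operatorname{lk}(x)$ are the 2-faces through $x$.

Part (a) of the next lemma goes back to Barnette [4].

**Lemma 2.1.** *Let $X\in\mathcal N(d)$, $d\ge1$.*

*(a) The graphs $G(X)$ and $\Lambda(X)$ are $(d+1)$-connected.*

*(b) For every facet $F$, the graph $G(X)-F$ is connected.*

**Proof.** Both parts are clear for $d=1$. We use induction on $d$.

(a) By duality it suffices to treat $G(X)$. Suppose $S$ is a minimal separating set with $|S|\le d$, and let $x\in S$. Then $x$ has neighbours in two components of $G(X)-S$.

In $G(\operatorname{lk}x)$, delete the vertices that belong to $S$. Delete also each edge (2-face) containing a vertex of $S\setminus\{x\}$ that is not adjacent to $x$. This makes at most $d-1$ deletions, so the remaining graph is connected. Each remaining edge $P$ gives a path $P\setminus\{x\}$ in $G(X)-S$. Thus all neighbours of $x$ outside $S$ lie in one component, a contradiction.

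(b) For $x\in F$, let $O_x$ be the non-empty set of neighbours of $x$ outside $F$. By induction it spans a connected subgraph of $G(\operatorname{lk}x)$. An edge of this subgraph is a 2-face $P$ with $P\cap F=\{x\}$. So $O_x$ lies in one component of $G(X)-F$.

If $xy$ is an edge of $F$, a 2-face through $xy$ and not in $F$ gives a path from $O_x$ to $O_y$ outside $F$. Since $G(\partial F)$ is connected, all the $O_x$ lie in one component. Every component meets some $O_x$, so there is only one. $\Box$

**Definition 2.2.** For $1\le j\le d$, put

$$\phi_j(X)=\sum_{\dim\alpha=j}(|\alpha|-j)+\sum_{\dim\beta=j+1}(|\beta|-j-2),$$

where the sums run over faces. The second sum is empty for $j=d$.

Thus $\phi_j=f_j$ for simplicial $X$. In general, $\phi_1=f_1+\sum_P(|P|-3)$ and $\phi_d=f_{0d}-df_d$.

## 3. Splitting a patch

**Definition 3.1.** A *patch* of $X$ is a non-empty set of vertices which induces a connected subgraph of $G(X)$ and is disjoint from some facet.

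By Lemma 2.1 (b), the complement of a facet is a patch.

Let $d\ge2$, let $C$ be a patch, and put $U=V\setminus C$. Since $\Lambda(X)$ is connected, some facet $F$ meets $C$ and has a $(d-1)$-face $\rho^*$ contained in $U$. We fix the following notation.

- $R=F\cap U$. Note that $|R|\ge d$.
- $E$ is a connected component of $F\cap C$ in $G(X)$.
- $C_1,\dots,C_r$ ($r\ge0$) are the connected components of $C\setminus E$ in $G(X)$.

We call this a *splitting* of $C$. Then $E$ is a patch of $\partial F$, and its neighbours in $F\setminus E$ lie in $R$. Each $C_i$ is a patch of $X$, smaller than $C$. It has a neighbour in $E$, and all its neighbours outside $C_i$ lie in $U\cup E$.

This permits induction, first on $d$ and then on $|C|$.

## 4. Contractible sets of vertices

Let $G$ be a graph, $C$ a non-empty set of its vertices, and $q:V(G)\to\mathbb R^n$. Consider the following equations for $z:C\to\mathbb R^n$:

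$$\langle q_x-q_y,\ z_x-z_y\rangle=0\quad\text{for each edge } xy\subseteq C,\tag{3}$$

$$\langle q_u,\ z_x-z_y\rangle=0\quad\text{whenever } u\notin C \text{ is adjacent to both } x,y\in C.\tag{4}$$

Let $\nu_n(G,C)$ be the least dimension of the solution space as $q$ varies. It is attained for generic $q$, that is, on a non-empty Zariski open set.

**Definition 4.1.** The set $C$ is *$n$-contractible* in $G$ if $\nu_n(G,C)=n$, that is, if for some $q$ all solutions are constant.

For $C=V(G)$, the solutions are the infinitesimal motions of the framework $(G,q)$. So a graph with at least $n$ vertices is generically $n$-rigid if and only if $\nu_n(G,V(G))\le\binom{n+1}{2}$.

We write $G/A$ for the simple graph obtained by identifying the vertices of $A$.

**Lemma 4.1.** *If $A\subseteq C$ and $A$ is $n$-contractible in $G$, then $\nu_n(G,C)\le\nu_n(G/A,C/A)$.*

**Proof.** Let $a$ be the new vertex of $G/A$. Choose generic $q$ on $V(G/A)$ and generic $q'$ on $A$. Put $q_x=q_a+\varepsilon q'_x$ for $x\in A$. Divide the equations (3) of the edges inside $A$ by $\varepsilon$, and then set $\varepsilon=0$. By semicontinuity of rank, the solution space of this limit system has dimension at least $\nu_n(G,C)$.

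If $y\in C\setminus A$ is adjacent to $x,x'\in A$, the limit equations of $xy$ and $x'y$ give $\langle q_y-q_a,z_x-z_{x'}\rangle=0$. Hence $z|_A$ solves the system of $(G,A)$ for the generic configuration given by $q'$ on $A$, by $q_y-q_a$ on $C\setminus A$, and by $q$ elsewhere. So $z$ is constant on $A$. The limit system now reduces to that of $(G/A,C/A)$. $\Box$

## 5. $(d+1)$-rigidity of polyhedral pseudomanifolds

Let $\prec$ be a linear order on $V$. In each 2-face $P$, join every vertex except the first to the nearest earlier vertex in each of the two directions around $P$. This gives a triangulation of the polygon $P$ by diagonals. Let $G_\prec=G_\prec(X)$ be the union of these graphs. When $d=1$, we apply the construction to the polygon $X$ itself.

For $d\ge2$, the graph $G_\prec$ contains $G(X)$ and has $\phi_1(X)$ edges. On a facet $F$ it induces $G_\prec(\partial F)$.

**Lemma 5.1.** *Let $W$ be an initial segment of $\prec$, and let $A$ be a component of $G(X)-W$. The edges of $G_\prec$ that meet $A$ lie in $A\cup W$. They depend only on $A$ and on the order within $A$.*

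**Proof.** Let $P$ be a 2-face meeting $A$. Either $P\subseteq A$, or $P\cap A$ is a union of arcs of $P\setminus W$, each bounded by vertices of $W$. A vertex on any arc of $P\setminus W$ is joined in $P$ only to vertices of that arc and to its bounding vertices. These edges are determined by the order within the arc. $\Box$

Now let $d\ge2$ and fix a splitting of a patch $C$. Let $\prec$ be any order that lists $U$ first, then $E$, and then $C\setminus E$. By Lemma 5.1, no edge of $G_\prec$ joins two different $C_i$. Let $G'$ be obtained from $G_\prec$ by contracting each $C_i$ to a vertex $c_i$. Define:

- $N_i$, the set of neighbours of $c_i$ in $G'$;
- $R_i$, the set of vertices of $R\cap N_i$ that have a $G'$-neighbour in $E$;
- $\Gamma_i$, the bipartite graph formed by the edges of $G'$ between $E\cap N_i$ and $(U\setminus F)\cap N_i$.

**Lemma 5.2.** *The graph $\Gamma_i$ contains a forest with at least $d-|R_i|$ edges.*

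**Proof.** Let $E_1\neq\emptyset$ be the set of vertices of $E$ that have a $G(X)$-neighbour in $C_i$. For $x\in E_1$, let $Y_x$ be the set of these neighbours. It is disjoint from $F$.

Let $P$ be a 2-face through $x\in E_1$ in which the neighbours of $x$ are $c\in Y_x$ and $y\notin C_i$. Walk along $P$ from $c$, away from $x$. Let $t(P)$ be the first vertex not in $C_i$. Then $t(P)\in(U\cup E)\cap N_i$.

If $t(P)\ne y$, then $t(P)$ is not adjacent to $x$ in $G(X)$. In that case $t(P)\notin F$, and $x$ and $t(P)$ determine $P$. Moreover, whenever $t(P)\in U$, it is joined to $x$ in $G_\prec$, because the vertices passed on the walk come after $x$. So exactly one of the following holds:

1. $t(P)\in U\setminus F$, and $x\,t(P)$ is an edge of $\Gamma_i$;
2. $t(P)=y\in R_i$;
3. $t(P)=y\in E_1$.

Let $E_2$ be the set of vertices of $E_1$ that lie on an edge of $\Gamma_i$.

*Case 1: $E_2=E_1$.* Fix $x\in E_1$ and $c\in Y_x$. The graph $G(\operatorname{lk}x)$ is $d$-connected, and at least $d$ of its vertices lie in $F$. By Menger's theorem, it has $d$ paths from $c$ to these vertices that are disjoint except at $c$.

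On each path, take the first edge $P$ that leaves $Y_x$. These $d$ edges have distinct ends $y$, so the $d$ vertices $t(P)$ are distinct. For $P$ of type 1, choose the edge $x\,t(P)$. For $P$ of type 3, choose any edge of $\Gamma_i$ at $t(P)$. At most $|R_i|$ of the $P$ have type 2, so at least $d-|R_i|$ edges are chosen. They form a forest, since each vertex of $E\setminus\{x\}$ lies on at most one of them.

*Case 2: $E_2\ne E_1$.* Let $x\in E_1\setminus E_2$. Type 1 does not occur at $x$, so no edge of $\operatorname{lk}(x)$ joins $Y_x$ to a vertex outside $F\cup Y_x$. By Lemma 2.1 (b), applied to $\operatorname{lk}(x)$, all neighbours of $x$ outside $F$ belong to $Y_x$.

Let $y$ be a neighbour of $x$ in $F$. A 2-face through $xy$ and not in $F$ then has type 2 or 3, so $y\in R_i\cup E_1$. Thus in the $d$-connected graph $G(\partial F)$, every neighbour of the set $E_1\setminus E_2$ outside it lies in $R_i\cup E_2$.

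Consequently, either $R_i=R$, or $R_i\cup E_2$ separates $E_1\setminus E_2$ from $R\setminus R_i$. In both cases $|R_i|+|E_2|\ge d$. One edge of $\Gamma_i$ at each vertex of $E_2$ gives the required forest. $\Box$

**Proposition 5.1.** *Let $C$ be a patch of $X\in\mathcal N(d)$, $d\ge1$. There is an order on $C$ such that $C$ is $(d+1)$-contractible in $G_\prec$ whenever $\prec$ lists $V\setminus C$ first and then $C$ in this order.*

**Proof.** For $d=1$, the patch is an arc $x_1\cdots x_k$, which we order as written. Every $x_l$ is joined to the vertex $u$ that follows $x_k$. So $z_{x_l}-z_{x_{l+1}}$ is orthogonal to both $q_u$ and $q_{x_l}-q_{x_{l+1}}$, and vanishes for generic $q$.

Let $d\ge2$, and take a splitting of $C$. List $U,E,C_1,\dots,C_r$ in turn, using the orders supplied by induction for the patch $E$ of $\partial F$ and the patches $C_i$ of $X$. By Lemma 5.1, $E$ is $d$-contractible in $G_\prec(\partial F)$, and its neighbours there lie in $E\cup R$. Likewise, each $C_i$ is $(d+1)$-contractible in $G_\prec$, and remains so when other $C_l$ are contracted. By Lemma 4.1, it suffices to show that $E\cup\{c_1,\dots,c_r\}$ is $(d+1)$-contractible in $G'$.

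Let $e$ be the last basis vector of $\mathbb R^{d+1}$, and put $H=e^\perp$. Choose $q$ generic subject to $q_v\in H$ for all $v\in E\cup R$. Let $z$ be a solution of (3) and (4).

The projections to $H$ of the vectors $z_x$, $x\in E$, solve the system of $E$ in $G_\prec(\partial F)$. So they are all equal. After subtracting a constant, we may write $z_x=w_xe$ for $x\in E$.

Fix $c=c_i$. For $x\in E$ and $u\in U\setminus F$, put

$$\bar q_x=\frac{q_c-q_x}{\langle q_c,e\rangle},\qquad \bar q_u=\frac{q_u}{\langle q_u,e\rangle}.$$

These are independent generic points of the affine hyperplane $e+H$. Equations (3) and (4) give

$$\langle\bar q_x,z_c\rangle=w_x\ \ (x\in E\cap N_i),\qquad \langle\bar q_u,z_c\rangle=w_x\ \ (xu\in\Gamma_i),\qquad \langle q_u,z_c\rangle=0\ \ (u\in R_i).$$

Hence $z_c$ is orthogonal to $q_u$ for $u\in R_i$, and to $\bar q_u-\bar q_x$ for each edge $xu$ of the forest in Lemma 5.2. These are at least $d$ vectors in $H$. Because the edges form a forest, their values can be prescribed arbitrarily by a choice of $q$. So for generic $q$ they span $H$. It follows that $z_c=w_ce$ for some scalar $w_c$, and that $w_x=w_c$ for all $x\in E\cap N_i$.

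Finally, let $xy$ be an edge of $G(X)$ inside $E$, with $x\prec y$. Take a 2-face $P$ with $P\cap F=\{x,y\}$.

- If $P$ misses $U$, then the path $P\setminus\{x,y\}$ lies in one $C_i$. So $w_x=w_{c_i}=w_y$.
- Otherwise, walk along $P$ from $y$, away from $x$, to the first vertex $u\in U$. Both $x$ and $y$ are joined to $u$ in $G_\prec$, and $u\notin F$. So (4) gives $w_x=w_y$.

Since $E$ is connected and each $c_i$ has a neighbour in $E$, the solution $z$ is constant. $\Box$

**Theorem 1.** *Let $X\in\mathcal N(d)$, $d\ge2$. The 2-faces of $X$ can be triangulated by diagonals so that the resulting graph is generically $(d+1)$-rigid. In particular, $g_2(X)\ge0$. For $d\ge3$, moreover, $g_2(X)\ge g_2(\partial F)$ for every facet $F$.*

**Proof.** We show by induction on $d\ge1$ that some $G_\prec$ is generically $(d+1)$-rigid. For $d=1$, it is a triangulated polygon, which is generically 2-rigid.

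For $d\ge2$, take any facet $F$, and order it so that $G_\prec(\partial F)$ is generically $d$-rigid. Then list the patch $C=V\setminus F$ as in Proposition 5.1. Every vertex of $F$ has a neighbour in $C$, so $G_\prec/C$ is the cone over $G_\prec(\partial F)$.

Place $F$ generically in a hyperplane and the apex outside it. An infinitesimal motion of the cone is determined by its components along the hyperplane on $F$, together with the velocity of the apex. These motions therefore form a space of dimension at most $\binom{d+1}{2}+d+1=\binom{d+2}{2}$. By Lemma 4.1, $G_\prec$ is generically $(d+1)$-rigid. Counting the equations (3) gives $\phi_1(X)\ge(d+1)f_0-\binom{d+2}{2}$.

For the last assertion, note that a vertex $u\notin C$ with $k\ge1$ neighbours in $C$ contributes at most $k-1$ independent equations (4). So the rank $(d+1)(|C|-1)$ of the system of $C$ is at most the number of edges lost in passing to $G_\prec/C$. Thus

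$$\phi_1(X)\ge\phi_1(\partial F)+|F|+(d+1)(|C|-1),$$

which says that $g_2(X)\ge g_2(\partial F)$. $\Box$

## 6. Vertex-facet incidences

Write $a_+=\max(a,0)$. For a patch $C$ of $X\in\mathcal N(d)$ and a facet $K$ meeting $C$, put

$$\ell(K,C)=|K\cap C|-1-(d-1-|K\setminus C|)_+ .$$

Let $\ell_X(C)$ be the sum of these numbers over all facets meeting $C$.

Let $d\ge2$ and fix a splitting of $C$. For a facet $K$, let $u=|K\cap U|$ and $e=|K\cap E|$, and let $s=s(K)$ be the number of $C_i$ that meet $K$. Call $K$ *thick* if $u+e\ge d$, and *thin* otherwise. A thin facet has $s=1$, because $|K|\ge d+1$ and $G(\partial K)$ is $d$-connected.

For a $(d-1)$-face $\rho$ of $F$, let $K_\rho$ be the other facet containing $\rho$. Suppose $\rho$ meets $E$. If it also meets $C\setminus E$, then $d\ge3$ and $\rho\cap U$ separates the $(d-1)$-connected graph $G(\partial\rho)$. Therefore

$$|\rho\cap U|\ge d-1\quad\text{or}\quad\rho\subseteq U\cup E.\tag{5}$$

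In either case $K_\rho$ is thick.

**Definition 6.1.** A $(d-1)$-face $\rho$ of $F$ is *covered* by $C_i$ if it meets $E$, has at most $d-2$ vertices in $U$, and satisfies $K_\rho\setminus F\subseteq C_i$. A facet $K\ne F$ is *good* if it is thick, it meets $E$, and $K\cap F$ is not covered by any $C_i$.

By (5), if $\rho$ is covered by $C_i$, then $\rho\subseteq U\cup E$ and $K_\rho$ meets no other $C_l$.

**Lemma 6.1.** *We have*

$$\ell_X(C)\ \ge\ \sum_i\ell_X(C_i)+\ell_{\partial F}(E)+|E|-1+\sum_{K\ \mathrm{good}}s(K).$$

**Proof.** For a facet $K$ meeting $C$, let $\gamma(K)=\ell(K,C)-\sum_i\ell(K,C_i)$, where the sum is over the $C_i$ meeting $K$. From the definition, $\gamma(K)=0$ if $K$ is thin, and

$$\gamma(K)=s+e-1-(d-1-u)_+\quad\text{if $K$ is thick.}$$

So $\gamma(K)\ge0$ always, and $\gamma(K)\ge s$ if $K$ is thick and meets $E$. Also $\gamma(F)\ge|E|-1$.

Now let $K=K_\rho$, where $\rho$ meets $E$, and put $u_\rho=|\rho\cap U|$. By (5), the contribution of $\rho$ to $\ell_{\partial F}(E)$ is $e-1-(d-2-u_\rho)_+$. Subtracting it from $\gamma(K)$ leaves

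$$s-(d-1-u)_++(d-2-u_\rho)_+ .$$

This is at least $s$ if $u>u_\rho$ or $u_\rho\ge d-1$. Otherwise it equals $s-1$, and $K\setminus F\subseteq C\setminus E$. In that case $K\setminus F$ is connected by Lemma 2.1 (b), so $\rho$ is covered and $s-1=0$.

Summing over all $K$ proves the lemma. $\Box$

**Lemma 6.2.** *Each $C_i$ meets at least $d$ good facets.*

**Proof.** *Case 1: some $\rho_0$ is covered by $C_i$.* The graph $\Lambda(\partial F)$ is $d$-connected, so it has $d$ internally disjoint paths from $\rho_0$ to $\rho^*$. On such a path, let $\rho'$ be the first member not covered by $C_i$, and let $\rho$ be its predecessor.

The $(d-2)$-face $\tau=\rho\cap\rho'$ lies in $U\cup E$. It has at least $d-1$ vertices, of which at most $d-2$ are in $U$. So $\tau$ meets $E$. In particular $\rho'\ne\rho^*$, and $\rho'$ is an internal vertex of the path.

The facets containing $\tau$ form a cycle $F,K_1,\dots,K_n$, with $n\ge2$, $K_1=K_\rho$ and $K_n=K_{\rho'}$. For $1<t<n$ we have $K_t\cap F=\tau$. Let $t$ be the least index with $K_t\setminus F\not\subseteq C_i$, or let $t=n$ if there is none. Then $t\ge2$. The facet $K_t$ meets $C_i$, since $K_{t-1}\cap K_t$ has a vertex outside $F$. We claim that $K_t$ is good.

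- If $t=n$, it is thick by (5). The face $\rho'$ is not covered by $C_i$. It is not covered by another $C_l$ either, since $K_n$ meets $C_i$.
- If $t<n$, then $K_t$ has a vertex outside $F\cup C_i$. If that vertex is in $U$, then $u+e\ge|\tau|+1\ge d$. If it is in another $C_l$, then $s\ge2$. Either way $K_t$ is thick, and $K_t\cap F=\tau$ is not a $(d-1)$-face.

The intersection $K_t\cap F$ is $\rho'$ or $\tau$, and so it determines the path. We thus obtain $d$ distinct good facets meeting $C_i$.

*Case 2: no face is covered by $C_i$.* Now every thick facet other than $F$ that meets both $E$ and $C_i$ is good. Take an edge $xc$ with $x\in E$ and $c\in C_i$. It lies in at least $d$ facets, none of which is $F$. If they are all thick, we are done.

Otherwise let $K_0$ be a thin one. Take $d$ internally disjoint paths from $K_0$ to the thick facet $F$ in $\Lambda(\operatorname{lk}x)$. A thin facet meeting $C_i$ has at most $d-1$ vertices outside $C_i$, so each of its $(d-1)$-faces meets $C_i$. Hence the first thick facet on each path meets $C_i$.

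This facet is not $F$. Indeed, any facet meeting $F$ in a $(d-1)$-face through $x$ is thick, by (5). So we again have $d$ distinct good facets meeting $C_i$. $\Box$

**Proposition 6.1.** *Every patch $C$ of $X\in\mathcal N(d)$, $d\ge1$, satisfies $\ell_X(C)\ge d(|C|-1)$.*

**Proof.** For $d=1$, the number $\ell_X(C)$ counts the edges of the arc $C$. For $d\ge2$, Lemmas 6.1 and 6.2 and induction give

$$\ell_X(C)\ge d(|C|-|E|-r)+(d-1)(|E|-1)+(|E|-1)+dr=d(|C|-1).\qquad\Box$$

**Theorem 2.** *For $X\in\mathcal N(d)$, $d\ge1$, put*

$$\delta(X)=f_{0d}-d(f_0+f_d)+(d+2)(d-1).$$

*Then $\delta(X)\ge0$. For $d\ge2$, moreover, $\delta(X)\ge\delta(\partial F)$ for every facet $F$, and $\delta(X)\ge\delta(\operatorname{lk}x)$ for every vertex $x$.*

**Proof.** For $d=1$ we have $\delta=0$. Let $d\ge2$, let $F$ be any facet, and put $C=V\setminus F$. Every facet $K\ne F$ meets $C$, and

$$|K|-d=\ell(K,C)+(|K\cap F|-d+1)_+ .$$

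Sum this over $K$, keeping the last term only for the facets adjacent to $F$. By Proposition 6.1,

$$\phi_d(X)\ge(|F|-d)+d(f_0-|F|-1)+\phi_{d-1}(\partial F).$$

This rearranges to $\delta(X)\ge\delta(\partial F)$, and $\delta(X)\ge0$ follows by induction. The assertion about links follows from $\delta(X^*)=\delta(X)$. $\Box$

## 7. LBT for polyhedral normal pseudomanifolds

**Theorem 3.** *Let $X\in\mathcal N(d)$, $d\ge2$. The inequality*

$$\phi_j(X)\ge\begin{cases}\binom{d+1}{j}f_0-j\binom{d+2}{j+1},&1\le j<d,\\[2pt] df_0-(d+2)(d-1),&j=d,\end{cases}\tag{6}$$

*holds in each of the following cases:*

*(a) $j=1$, $j=d-1$ or $j=d$;*

*(b) $j=2$, and the boundary of every 3-face is a 2-sphere;*

*(c) $j<d$, and every $(j+1)$-face is a simplex, so that $\phi_j=f_j$.*

*In particular, (6) holds for all $j$ if $X$ is simplicial, or if $X$ is a strongly regular cell complex of dimension at most four. Stacked spheres attain equality for every $j$ and every $f_0\ge d+2$.*

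**Proof.** (a) The cases $j=1$ and $j=d$ are Theorems 1 and 2. Each $(d-1)$-face lies in two facets. So Theorem 2, applied to the facets $K$, gives

$$2\phi_{d-1}(X)=\sum_K\big[\phi_{d-1}(\partial K)+2(|K|-d-1)\big]\ge(d+1)\sum_K(|K|-d)=(d+1)\phi_d(X).$$

The case $j=d-1$ now follows from the case $j=d$.

For (b) and (c) we may assume $2\le j<d$. We adapt the McMullen-Perles-Walkup reduction, which Kalai [9] used to prove (c) for polytopes. It suffices to show that

$$(j+1)\phi_j(X)\ge2\binom{d}{j-1}\phi_1(X)-(j-1)\binom{d+1}{j}f_0.\tag{7}$$

Indeed, substituting the bound for $\phi_1$ turns (7) into (6).

(c) Here $\phi_1=f_1$ and $(j+1)f_j=\sum_xf_{j-1}(\operatorname{lk}x)$. The links satisfy the hypothesis of (c) with $j-1$ in place of $j$. Induction on $j$ and the identity $\sum_xf_0(\operatorname{lk}x)=2f_1$ give (7).

(b) Put $b=\sum_P(|P|-3)$. Let $b(\beta)$ be the same sum over the 2-faces of a 3-face $\beta$. Euler's formula gives $f_1(\partial\beta)=3|\beta|-6-b(\beta)$. Each 2-face lies in at least $d-1$ three-dimensional faces. Hence

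$$\begin{aligned}\sum_x\phi_1(\operatorname{lk}x)&=\sum_P|P|+\sum_\beta\big(2f_1(\partial\beta)-3|\beta|\big)\\&=3\phi_2-2b-2\sum_\beta b(\beta)\ \le\ 3\phi_2-2db.\end{aligned}$$

By Theorem 1, the left side is at least $2df_1-\binom{d+1}{2}f_0$. Since $\phi_1=f_1+b$, this is (7) for $j=2$.

The right side of (6) is the number of $j$-faces of a stacked sphere (see [1, Section 4]), which gives the last assertion. $\Box$

**Corollary 7.1.** *Every Eulerian lattice in $\mathcal N(3)$, and in particular every strongly regular 3-sphere, satisfies*

$$f_{03}\ge3(f_0+f_3)-10,\qquad 2(f_1+f_2)\ge5(f_0+f_3)-10 .$$

*Consequently, the closed convex cone with apex $(5,10,10,5)$ spanned by the $f$-vectors of strongly regular 3-spheres is given by $f_0-f_1+f_2-f_3=0$ and*

$$f_0\ge5,\quad f_3\ge5,\quad f_1\ge2f_0,\quad f_2\ge2f_3,\quad 2(f_1+f_2)\ge5(f_0+f_3)-10 .$$

**Proof.** The first inequality is Theorem 2. The boundary of each facet is a 2-sphere, so it satisfies $f_0\le2f_2-4$. Summing over the facets gives $f_{03}\le4(f_2-f_3)$. Dually, $f_{03}\le4(f_1-f_0)$. Adding these two and using the first inequality gives the second.

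Ziegler [18, Section 5], using the spheres of [8], showed that the five listed inequalities describe the cone completely, provided that the last one holds for all strongly regular 3-spheres. $\Box$

Ziegler also raised the first inequality for Eulerian lattices in which only the vertex-facet incidence graph is assumed to be connected. In that generality it is false.

**Example 7.1.** Let $T$ be the 7-vertex torus, $u$ one of its vertices, and $v$ a new vertex. Let $T-u$ consist of the faces of $T$ not containing $u$. The complex $(v*T)\cup(u*(T-u))$ has face vector $(8,28,44,22)$. The links of $u$ and $v$ are tori, and the other vertex links are 2-spheres.

Attach the boundary of a 4-simplex at the single vertex $u$, and another at $v$. All vertex links now have Euler characteristic 2, and the face vector is $(16,48,64,32)$. So the face lattice is Eulerian and connected. But $f_{03}=128<134$ and $g_2=-6$.

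## 8. Remaining conjectures

For strongly regular cell complexes, Theorem 3 leaves open the range $3\le j\le d-2$.

**Conjecture 1.** *Inequality (6) holds for every $X\in\mathcal N(d)$ and every $j$.*

Our method also does not yield the topological term of Murai and Novik [11]. We expect it to persist.

**Conjecture 2.** *Let $X\in\mathcal N(d)$, $d\ge3$, be a strongly regular cell complex whose fundamental group needs $m$ generators. Then $g_2(X)\ge\binom{d+2}{2}m$.*

**Remark 8.1.** A covering argument, used in the simplicial case in [14], gives some evidence. A connected $k$-sheeted cover $\widetilde X$ again belongs to $\mathcal N(d)$, because the union of two intersecting cells of $X$ is simply connected. Also

$$g_2(\widetilde X)-\binom{d+2}{2}=k\Big(g_2(X)-\binom{d+2}{2}\Big).$$

Theorem 1 therefore gives $g_2(X)\ge(1-1/k)\binom{d+2}{2}$. In particular, $g_2(X)\ge\binom{d+2}{2}$ whenever $H_1(X;\mathbb Q)\ne0$.

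**Remark 8.2.** Equality in (1) and (2) is not confined to stacked spheres. For instance, the pyramid over any 3-polytope attains both bounds, and the dual of any stacked sphere attains (2). We have no classification of the extremal examples. We also do not know whether the rigidity statement in Theorem 1 holds for *every* choice of diagonals.
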